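# A short proof that isometric flows on orbit spaces are smooth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alexandrino and Radeschi proved that a continuous flow of isometries on the orbit space of a proper isometric action is smooth, and hence lifts to an equivariant flow. We give a short proof that uses no stratifications, blow-ups, Jacobi fields or regularity theory for partial differential equations. The main step is a criterion for an invariant function to be a polynomial, which follows from Cramer's rule and the fact that symmetric matrices have real eigenvalues. The proof also shows that every isometry between orbit spaces is a diffeomorphism, answering a question of Alexandrino and Lytchak.

## 1. Introduction

Let a Lie group $K$ act properly and isometrically on a Riemannian manifold $M$. Give the orbit space $X=M/K$ the distance between orbits, and let $\pi:M\to X$ be the projection. We identify functions on $X$ with invariant functions on $M$ and put $C^\infty(X)=C^\infty(M)^K$. A map between orbit spaces is *smooth* if it pulls smooth functions back to smooth functions. This applies in particular to $X\times\mathbb R=(M\times\mathbb R)/K$.

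A *continuous flow* is a continuous map $\varphi:X\times\mathbb R\to X$ with $\varphi_0=\mathrm{id}$ and $\varphi_{s+t}=\varphi_s\varphi_t$. A flow given only on $X\times I$, for an interval $I$ around $0$, extends to $\mathbb R$ by $\varphi_t=(\varphi_{t/n})^n$ with $n$ large.

**Theorem 1** (Alexandrino–Radeschi [3, Theorem 1.1]). *Every continuous flow of isometries $\varphi:X\times\mathbb R\to X$ is smooth, and is the projection of a smooth $K$-equivariant flow on $M$.*

In [3] the manifold is assumed complete. We do not need this.

### Previous work

The only proof of Theorem 1 that I know of is the original one, which later work such as [9] quotes. It has two layers.

The first layer comes from [2]. A focal index formula of Lytchak and Thorbergsson shows that suitable isometries of Euclidean quotients preserve the mean curvature of the orbits. They therefore commute weakly with the Laplacian, and elliptic regularity makes each $\varphi_t$ smooth.

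The second layer, in [3], gives joint smoothness in space and time. It uses induction on the strata, a blow-up with an adapted metric, a class of "blow-up functions", a local reduction with two further metrics, a parabolic bootstrap, and Schwarz's inverse function theorem for orbit spaces.

Alexandrino and Lytchak asked whether *every* isometry between orbit spaces is a diffeomorphism [1, Question 1.1]. They proved this for orbifold quotients and in dimension at most three. They also observed that the restriction theorems of Chevalley and Luna–Richardson give further instances. By [2], which also treats foliations, the answer is yes if the isometry preserves the codimensions of the orbits or if the quotient has no boundary. To my knowledge the general case was open.

### What is new

We replace the two layers by the following two statements, each with a short direct proof.

**Theorem 2.** *Every isometry $M/K\to M'/K'$ between orbit spaces of proper isometric actions is a diffeomorphism.*

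**Proposition 3.** *If $\varphi$ is a continuous flow on $X$ and each $\varphi_t$ is smooth, then $\varphi$ is smooth.*

Together they give the smoothness in Theorem 1. The new idea is Lemma 5, which leads to Theorem 2. Proposition 3 carries the Bochner–Montgomery theorem [4] over to orbit spaces, using the classical category and smoothing arguments (compare [5, 6]).

### Results we quote

Besides textbook analysis and the slice theorem [10], we use two published theorems. Neither involves a metric, and the proof in [3] also relies on both of Schwarz's theorems.

**(A) Smooth invariants** (Schwarz [11]). *For an orthogonal representation $V$ of a compact Lie group $G$, there is an invariant polynomial map $\sigma:V\to\mathbb R^N$ with $\sigma(0)=0$ such that $\sigma^*:C^\infty(\mathbb R^N)\to C^\infty(V)^G$ is onto.*

**(B) Isotopy lifting** (Schwarz [12, Corollary 2.4] for compact groups, Kankaanrinta [8] for proper actions). *Every smooth isotopy $X\times[0,1]\to X$ starting at the identity is induced by a smooth equivariant isotopy of $M$ starting at the identity.*

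The proof of smoothness does not use (B). As in [3], it serves only to deduce the last clause of Theorem 1.

## 2. Slices

This section recalls the standard reduction to representations [1, §1.2].

For $p\in M$, let $\nu_p$ be the normal space to the orbit $Kp$. The compact isotropy group $K_p$ acts orthogonally on $\nu_p$. The quotient $C_p=\nu_p/K_p$ inherits a distance, the function $|v|$, and the dilations $v\mapsto\lambda v$ for $\lambda\geq0$.

By the slice theorem, for small $r$ the map $[k,v]\mapsto k\exp_pv$ is an equivariant diffeomorphism from $K\times_{K_p}\{v\in\nu_p:|v|<r\}$ onto the $r$-neighbourhood of $Kp$. Moreover, the radial geodesic is the unique shortest path from $Kp$ to $\exp_pv$. So $\exp_p$ induces a homeomorphism $e_p$ from the $r$-ball about $0\in C_p$ onto the $r$-ball about $\pi p$. It satisfies $d(\pi p,e_pv)=|v|$, and a function $f$ on the latter ball is smooth exactly when $f\circ e_p$ is smooth.

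**Lemma 4.** *Let $\psi:M/K\to M'/K'$ be an isometry taking the orbit of $p$ to that of $p'$. There is an isometry $B:C_p\to C_{p'}$, commuting with dilations, such that $\psi\circ e_p=e_{p'}\circ B$ near $0$.*

*Proof.* Put $B=e_{p'}^{-1}\circ\psi\circ e_p$ on a small ball. For $0\le\lambda\le1$, uniqueness of shortest paths shows that $e_p(\lambda v)$ is the only point at distance $\lambda|v|$ from $\pi p$ and $(1-\lambda)|v|$ from $e_pv$. Hence $B(\lambda v)=\lambda Bv$, and $B$ extends to a bijection $C_p\to C_{p'}$ commuting with dilations. It is an isometry because of the tangent cone formula
$$d(v,w)=\lim_{\lambda\downarrow0}\lambda^{-1}d\big(e_p(\lambda v),e_p(\lambda w)\big).$$

To verify this formula, give $K$ a left-invariant, right-$K_p$-invariant metric inducing the given metric on $Kp=K/K_p$. The product metric on $K\times\nu_p$ descends to a metric on $K\times_{K_p}\nu_p$ whose orbit space is exactly $C_p$. This metric and the metric of $M$ are both invariant and agree at $p$. Their ratio therefore tends uniformly to $1$ on shrinking tubes about $Kp$, which gives the formula. ∎

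If $M$ and $M'$ are representations and $p=p'=0$, we may take $r=\infty$. Thus an isometry $V/G\to V'/G'$ that fixes the origin commutes with dilations.

## 3. A criterion for being a polynomial

Let a compact Lie group $G$, with Lie algebra $\mathfrak g$, act orthogonally on a Euclidean space $V$. Elements of $\mathfrak g$ act by skew-symmetric maps. So $\nu_p=(\mathfrak gp)^\perp$ is a linear subspace containing $p$, and the slice at $p$ is a neighbourhood of $p$ in $\nu_p$.

**Lemma 5.** *Let $f:V\to\mathbb R$ be continuous and invariant, with $f(\lambda x)=\lambda^\ell f(x)$ for all $\lambda>0$ and some integer $\ell\geq0$. Suppose that for every $p\neq0$ we have $\dim\nu_p\geq2$, and $f|_{\nu_p}$ agrees with a polynomial near $p$. Then $f$ is a polynomial.*

*Proof.* By the slice theorem, $f$ is smooth on $V\setminus\{0\}$. Let
$$F_k=D^kf:V\setminus\{0\}\to(V^*)^{\otimes k}.$$
These maps are $G$-equivariant. We show that $F_{\ell+1}=0$.

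**Step 1: the derivatives are rational on each slice.** Fix $p\neq0$. Choose $a_1,\dots,a_m\in\mathfrak g$ such that $a_1p,\dots,a_mp$ is an orthonormal basis of $\mathfrak gp$. Choose an orthonormal basis $b_1,\dots,b_n$ of $\nu_p$. For $x\in\nu_p$ consider the vectors
$$a_1x,\dots,a_mx,\ b_1,\dots,b_n.\tag{1}$$
Their determinant, relative to the orthonormal basis that they form at $x=p$, is the polynomial
$$\delta(x)=\det\big(\langle a_ix,a_jp\rangle\big)_{i,j},\qquad\delta(p)=1.$$
(If $m=0$, then $\delta=1$.) Let $\mathcal R$ be the ring of germs at $p$ of functions on $\nu_p$ of the form $P/\delta^j$, with $P$ a polynomial and $j\ge0$. It is closed under differentiation along $\nu_p$.

We claim that all components of $F_k|_{\nu_p}$ lie in $\mathcal R$. For $k=0$ this is the hypothesis. Suppose it holds for $k$. For $x\in\nu_p$ near $p$ we have
$$DF_k(x)(a_ix)=a_i\cdot F_k(x),\qquad DF_k(x)(b_j)=\partial_{b_j}\big(F_k|_{\nu_p}\big)(x),$$
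where the first identity comes from differentiating $F_k(gx)=g\cdot F_k(x)$ in $g$. Both right sides have components in $\mathcal R$. By Cramer's rule, any fixed vector of $V$ is a combination of the vectors (1) with coefficients in $\mathcal R$. So the claim holds for $F_{k+1}=DF_k$.

**Step 2: the poles are real.** For $\xi\in\nu_p$ we have
$$\delta(p+t\xi)=\det(I+tS),\qquad S_{ij}=\langle a_i\xi,a_jp\rangle.$$
The matrix $S$ is symmetric, because
$$S_{ij}-S_{ji}=-\langle\xi,[a_i,a_j]p\rangle=0.$$
Hence $\det(I+tS)$ has only real zeros. With Step 1 this gives:

$(*)$ *For all $p\neq0$, $\xi\in\nu_p$ and $k\ge0$, each component of $t\mapsto F_k(p+t\xi)$ agrees near $t=0$ with a rational function that has no poles in $\mathbb C\setminus\mathbb R$.*

**Step 3: there are no poles.** Fix $p\neq0$ and choose $\xi\in\nu_p$ linearly independent of $p$. The line $p+t\xi$ avoids the origin. It is normal to every orbit it meets, since $\langle a(p+t\xi),\xi\rangle=0$ for all $a\in\mathfrak g$. So $(*)$ applies at every point of this line.

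Let $q(t)$ be a component of $F_{\ell+1}(p+t\xi)$. Near each real $t$ it agrees with a rational function without nonreal poles. Rational functions that agree on an interval are equal, so $q$ is given by a single such function on all of $\mathbb R$. It has no real poles either, because $q$ is continuous. Thus $q$ is a polynomial.

On the other hand, $F_{\ell+1}$ is positively homogeneous of degree $-1$ and continuous at $\xi$. Therefore
$$F_{\ell+1}(p+t\xi)=t^{-1}F_{\ell+1}(\xi+p/t)\longrightarrow0\qquad(t\to+\infty).$$
Hence $q=0$, and so $F_{\ell+1}(p)=0$.

Since $V\setminus\{0\}$ is connected, $f$ agrees there with a polynomial. By continuity it agrees with it at $0$ too. ∎

Up to sign, $S$ is a shape operator of the orbit. Its eigenvalues are also used in [2], following [7], to compare mean curvatures. Here we need only that they are real. Showing that high derivatives vanish is the strategy of Terng's restriction theorem in the isoparametric case [13].

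## 4. Isometries are smooth

**Proposition 6.** *Let $V,V'$ be orthogonal representations of compact Lie groups $G,G'$, and let $A:V/G\to V'/G'$ be an isometry with $A(0)=0$. If $h$ is an invariant polynomial on $V'$, then $f=h\circ A$ is a polynomial on $V$.*

*Proof.* We use induction on $\dim V$, the case $V=0$ being trivial. We may assume that $h$ is homogeneous of degree $\ell$. Since $A$ commutes with dilations, the continuous invariant function $f$ is positively homogeneous of degree $\ell$.

Suppose first that $\dim\nu_p=1$ for some $p\neq0$. Then $Gp$ is open and closed in its sphere. Since $A$ matches the orbits in the two unit spheres, there are two possibilities.

* Both groups are transitive on the unit spheres. Then $h=c|x|^\ell$, where $c=0$ or $\ell$ is even. So $f=c|x|^\ell$ is a polynomial.
* Both unit spheres consist of two orbits, and so are disconnected. Then $V$ and $V'$ are lines with trivial actions, and $A$ is linear.

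We may now assume that $\dim\nu_p\geq2$ for all $p\neq0$. By Lemma 5 it suffices to fix $p\neq0$ and show that $f|_{\nu_p}$ is a polynomial near $p$.

Choose $p'$ with $A[p]=[p']$. Lemma 4 gives an isometry $B:C_p\to C_{p'}$ such that, for small $v\in\nu_p$,
$$A[p+v]=[p'+v']\quad\text{whenever }B[v]=[v'].$$
Here $|p'|=|p|$, $|v'|=|v|$ and $|p'+v'|=|p+v|$. Hence $\langle p',v'\rangle=\langle p,v\rangle$, and by dilation this holds for all $v$.

Split $\nu_p=\mathbb Rp\oplus W$ and $\nu_{p'}=\mathbb Rp'\oplus W'$ orthogonally. This gives metric products
$$C_p=\mathbb Rp\times W/G_p,\qquad C_{p'}=\mathbb Rp'\times W'/G'_{p'},$$
and we have just shown that $B$ has the form $B(sp,w)=(sp',B_sw)$. The points $(sp,w)$ and $(0,w)$ are at distance $|s||p|$, and so are their images. This forces $B_s=B_0$. The map $B_0:W/G_p\to W'/G'_{p'}$ is an isometry fixing $0$.

For $w'\in W'$, expand $h(p'+sp'+w')=\sum_is^ih_i(w')$. The $h_i$ are $G'_{p'}$-invariant polynomials. For small $s\in\mathbb R$ and $w\in W$ we get
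$$f(p+sp+w)=\sum_is^i\,(h_i\circ B_0)(w).$$
Since $\dim W<\dim V$, the right side is a polynomial by induction. ∎

**Proof of Theorem 2.** Let $\psi$ be the isometry, let $p\in M$, and take $p'$ and $B$ as in Lemma 4. Let $f\in C^\infty(M'/K')$. Cutting off and applying (A), we can write $f\circ e_{p'}=F\circ\sigma$ near $0$, with $F$ smooth and $\sigma$ an invariant polynomial map on $\nu_{p'}$. Then, near $0$,
$$f\circ\psi\circ e_p=F\circ(\sigma\circ B).$$
By Proposition 6, $\sigma\circ B$ is a polynomial map. So $f\circ\psi$ is smooth near $p$. Thus $\psi$ is smooth, and by symmetry so is $\psi^{-1}$. ∎

## 5. Joint smoothness

**Proof of Proposition 3.** The space $E=C^\infty(X)$ is closed in $C^\infty(M)$, so it is a Fréchet space. Define $T_t:E\to E$ by $T_tf=f\circ\varphi_t$. Convergence in $E$ implies pointwise convergence, so each $T_t$ has closed graph and is therefore continuous.

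**Step 1: for each $f\in E$, the curve $t\mapsto T_tf$ is continuous in $E$.** Cover $M$ by the interiors of countably many compact coordinate boxes $Q$. For each $Q$ and each multi-index $\alpha$, consider the map
$$\mathbb R\to C(Q),\qquad t\mapsto\partial^\alpha(T_tf)|_Q.$$
It is the limit, pointwise in $t$, of the corresponding iterated difference quotients with step $1/n$. These depend continuously on $t$, because $f\circ\varphi$ is continuous.

By Baire's theorem, a pointwise limit of a sequence of continuous maps from $\mathbb R$ to a metric space is continuous at every point of a dense $G_\delta$ set. Intersecting these sets over all $Q$ and $\alpha$, we find a point $t_0$ at which $t\mapsto T_tf\in E$ is continuous. The identity $T_{s+\tau}f=T_{s-t_0}T_{t_0+\tau}f$ then gives continuity at every $s$.

**Step 2: the functions $f$ with $f\circ\varphi$ smooth are dense in $E$.** Let $\rho_n$ be a standard sequence of compactly supported mollifiers on $\mathbb R$. For $f\in E$ put $f_n=\int\rho_n(s)\,T_sf\,ds$. By Step 1, $f_n\to f$ in $E$. Moreover,
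$$f_n(\varphi_tx)=\int\rho_n(s-t)\,(T_sf)(x)\,ds.$$
By Step 1, all $x$-derivatives of $(T_sf)(x)$ are jointly continuous in $(x,s)$. Differentiating under the integral shows that $f_n\circ\varphi$ is smooth.

**Step 3: these functions generate $E$ locally.** Fix $p\in M$ and let $\sigma:\nu_p\to\mathbb R^N$ be given by (A) for the group $K_p$. Let $\chi$ be a radial cutoff function on $\nu_p$, equal to $1$ near $0$ and compactly supported in the slice. Define $u\in E^N$ by $u\circ e_p=\chi\sigma$, extended by zero. By (A), each $f\in E$ equals $F\circ u$ near $\pi p$ for some smooth $F$.

By Step 2, there are $u_n\to u$ in $E^N$ with $u_n\circ\varphi$ smooth. The map $\sigma^*$ in (A) is a continuous linear surjection of Fréchet spaces. By the open mapping theorem, sequences tending to $0$ lift to sequences tending to $0$. So
$$\chi\cdot\big((u_n-u)\circ e_p\big)=R_n\circ\sigma,\qquad R_n\to0\ \text{ in }C^\infty(\mathbb R^N,\mathbb R^N).$$
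Thus $u_n=(\mathrm{id}+R_n)\circ u$ near $\pi p$.

Fix $n$ with $\|DR_n(0)\|<1$. Then $\mathrm{id}+R_n$ is a diffeomorphism near $0=u(\pi p)$, with local inverse $\Theta$. It follows that $f=F\circ\Theta\circ u_n$ near $\pi p$. Therefore
$$f\circ\varphi=F\circ\Theta\circ(u_n\circ\varphi)$$
is smooth near every point of $\varphi^{-1}(\pi p)$. Since $p$ and $f$ were arbitrary, $\varphi$ is smooth. ∎

## 6. Proof of Theorem 1

Each $\varphi_t$ is a diffeomorphism by Theorem 2, so $\varphi$ is smooth by Proposition 3.

By (B), there is a smooth equivariant isotopy $H_t$ of $M$, for $0\le t\le1$, that covers $\varphi_t$ and has $H_0=\mathrm{id}$. It remains to replace this isotopy by a flow. The vector field $Z=\partial_tH_t|_{t=0}$ is smooth and invariant, and $Zf=\partial_tT_tf|_{t=0}$ for all $f\in C^\infty(X)$.

By the group law, the smooth function $w(x,t)=(T_{-t}f)(x)$ satisfies $\partial_tw+Zw=0$. So $w(c(t),t)$ is constant for each integral curve $c$ of $Z$. Smooth invariant functions separate orbits, and hence
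$$\pi c(t)=\varphi_t(\pi c(0)).$$

On a bounded time interval, $\pi c$ therefore stays in a compact set. So $c$ stays in $K\cdot Q$ for some compact $Q\subset M$. By invariance, the integral curves starting in $K\cdot Q$ have a uniform time of existence. Thus $Z$ is complete, and its flow is equivariant and projects to $\varphi$. ∎

## 7. Two complements

The two variants of Theorem 1 stated in [3] also follow.

**Lie group actions** [3, Corollary 1.3]. *A continuous isometric action of a Lie group $L$ on $X$ is smooth.*

Each element of $L$ acts smoothly by Theorem 2. Repeat Section 5 with $L$ in place of $\mathbb R$ and $(T_gf)(x)=f(gx)$. Step 1 uses only that $L$ is a Baire space and that $T_{hg}=T_gT_h$. In Step 2 put $f_n(x)=\int_L\rho_n(g)f(gx)\,dg$, with right Haar measure, so that
$$f_n(hx)=\int_L\rho_n(gh^{-1})f(gx)\,dg.$$
Step 3 is unchanged.

**Non-invariant metrics** [3, Remark 1.2]. *Theorem 1 holds for a proper action whose orbits are the leaves of a singular Riemannian foliation of a complete manifold $(M,g)$, even if $g$ is not invariant.*

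Such orbits are equidistant, which means that each function $d(\cdot,Kp)$ is invariant. The Hessian of $\frac12d(\cdot,Kp)^2$ along $Kp$ induces the quotient inner product on $TM/T(Kp)$. So $K$ preserves the norms of covectors conormal to orbits. Average the dual metric of $g$ over $K$, with a cutoff function as usual for proper actions. This gives an invariant metric $\bar g$ with the same norms on conormal covectors.

The differential of an invariant locally Lipschitz function is conormal wherever it exists. By Rademacher's theorem, $g$ and $\bar g$ thus have the same invariant $1$-Lipschitz functions. Hence they define the same distance on $X$, and Theorem 1 applies to $(M,\bar g)$.
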